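\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\df}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}

\title{Polarizable Carnot groups are of Heisenberg type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In Carnot groups of arbitrary step, we study homogeneous norms that are smooth and $\infty$-harmonic away from the identity. We prove that such a norm exists only on Euclidean spaces and on groups of Heisenberg type, where it is a multiple of the Euclidean norm or of Kaplan's norm, respectively. In particular, these are the only polarizable Carnot groups in the sense of Balogh and Tyson, as had been conjectured.
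\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On which Carnot groups does a single homogeneous norm produce the fundamental solutions of all the $p$-Laplacians? In $\R^n$ the Euclidean norm does so. The same is true of Kaplan's norm $(|x|^4+16|z|^2)^{1/4}$ on a group of Heisenberg type, see \cite{Kaplan} for $p=2$ and \cite{CDG,HH} for the other exponents.

Balogh and Tyson \cite{BT} isolated the property behind these formulas. Let $\Gamma$ be Folland's fundamental solution of the sub-Laplacian on a Carnot group of homogeneous dimension $Q\geq3$. The group is \emph{polarizable} if $N=\Gamma^{1/(2-Q)}$ is \emph{$\infty$-harmonic}, that is, if away from the identity
\begin{equation}\label{e:infty}
\Delta_\infty N:=\tfrac12\langle\nabla|\nabla N|^2,\nabla N\rangle=0,
\end{equation}
where $\nabla$ is the horizontal gradient. Polarizable groups have explicit $p$-harmonic fundamental solutions and ring capacities. They also have polar coordinates with horizontal radial curves, which extend those found by Kor\'anyi and Reimann \cite{KR} in the Heisenberg group. Groups of Heisenberg type have remained the only non-abelian examples, and it is a longstanding conjecture that there are no others, see \cite{Tyson2}.

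We prove this conjecture. It turns out that the relation between $N$ and the sub-Laplacian is not needed. We call \emph{gauge} a continuous function that is $1$-homogeneous under the dilations and positive away from the identity. Regularity of a gauge always refers to the complement of the identity. Our main result is the following.

\begin{theorem}[Smooth $\infty$-harmonic gauges]\label{t:main}
Let $G$ be a subRiemannian Carnot group of rank at least $2$, and let $N$ be a smooth $\infty$-harmonic gauge on $G$. Then either $G$ is abelian and $N$ is a multiple of the Euclidean norm, or $G$ is of Heisenberg type and $N$ is a multiple of Kaplan's norm.
\end{theorem}

The conjecture is a special case.

\begin{corollary}\label{c:polar}
A Carnot group with $Q\geq3$ is polarizable if and only if it is abelian or of Heisenberg type.
\end{corollary}

The theorem also answers the opening question, already for two exponents. Given a gauge $N$ and $p\in(1,\infty)$, set $u_p:=N^{(p-Q)/(p-1)}$ if $p\neq Q$, and $u_Q:=\log N$.

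\begin{corollary}\label{c:two}
Let $N$ be a smooth gauge on a Carnot group $G$ of rank at least $2$. If $u_p$ is $p$-harmonic away from the identity for two different values of $p\in(1,\infty)$, then $G$ and $N$ are as in Theorem~\ref{t:main}.
\end{corollary}

The closest earlier results that we know are the following. An anisotropic Heisenberg group that is not polarizable appears in \cite{BT}. In \cite{Tyson1}, Tyson characterized polarizability through the existence of suitable horizontal polar coordinates. In \cite{Tyson2} he proved that a step-two group is of Heisenberg type if a norm of Kaplan's form gives the fundamental solution. He also formulated a stability conjecture that would imply Corollary~\ref{c:polar} in step two, and verified it for a sequence of anisotropic Heisenberg groups. We are not aware of an earlier proof of Corollary~\ref{c:polar} in step two, nor of any bound on the step of a polarizable group.

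\subsection{The basic case of the steepest gradient lines}
Our starting point is an idea of Le Donne and Paddeu \cite{LP}: write the normal equation with a right-invariant co-vector, and test it against the dilations. We first show what this gives in the simplest situation.

Let $\g=V_1\oplus\dots\oplus V_s$ be the Lie algebra of $G$, and let $X_1,\dots,X_m$ be an orthonormal basis of $V_1$. We regard $Y\in\g$ as a left-invariant vector field and write $Y^\dagger$ for the corresponding right-invariant one. The slope $|\nabla N|$ of a $C^2$ gauge is invariant under dilations, so it has a positive maximum. We say that $N$ is \emph{normalized} if this maximum is $1$.

\begin{lemma}\label{l:steepest}
Let $N$ be a normalized $\infty$-harmonic gauge of class $C^2$. If $|\nabla N(g)|=1$, then $g=\exp(N(g)X)$ for some unit vector $X\in V_1$.
\end{lemma}

\begin{proof}
The integral curve $\gamma:(0,\infty)\to G$ of $\nabla N$ through $g$ issues from the identity and satisfies $|\nabla N(\gamma(t))|=1$ and $N(\gamma(t))=t$, see Lemma~\ref{l:lines}. Since $Y^\dagger$ commutes with each $X_i$, we have
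\begin{equation}\label{e:transport}
\langle\nabla N,\nabla(Y^\dagger N)\rangle=\tfrac12Y^\dagger|\nabla N|^2,\qquad\forall Y\in\g.
\end{equation}
The right-hand side vanishes along $\gamma$, because the slope is maximal there. Hence $\lambda(Y):=(Y^\dagger N)(\gamma(t))$ does not depend on $t$, and the control of $\gamma$ is given by
\begin{equation}\label{e:normal}
(X_iN)(\gamma(t))=\lambda(\Ad_{\gamma(t)}X_i),\qquad i=1,\dots,m.
\end{equation}
This is the normal equation with co-vector $\lambda$.

We now use the dilations. For $Y\in V_j$ the function $Y^\dagger N$ is homogeneous of degree $1-j$, so $|\lambda(Y)|\leq Ct^{1-j}$ for all $t>0$. Letting $t\to\infty$, we see that $\lambda$ vanishes on $V_2\oplus\dots\oplus V_s$. The right-hand side of \eqref{e:normal} is therefore $\lambda(X_i)$. Thus the control is a constant unit vector $X$, and $\gamma(t)=\exp(tX)$.
\end{proof}

If $\vec\delta$ is the generator of the dilations, then Euler's relation $\vec\delta N=N$ reads $\lambda(\vec\delta(\gamma(t)))=t$ along $\gamma$. This is the identity from which \cite{LP} deduces, by counting degrees of homogeneity, that normal curves escape at rate $t^{1/s}$. In our situation the same count forces $\lambda$ to have degree one, and the escape is along a line.

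\subsection{The strategy of the proof}
We first show that the slope of $N$ is maximal exactly on the horizontal lines through the identity. We then compare the gradient with the dilations through the vector field
\[
W:=N\nabla N-\vec\delta .
\]
This field preserves the slope and vanishes on those lines. Consequently no non-constant orbit can converge to one of their points, and the linearization of $W$ there has purely imaginary spectrum. An abnormal horizontal line would produce a negative eigenvalue. Hence $G$ is abelian or a M\'etivier group, and in particular its step is at most two.

In a M\'etivier group, the same spectral information determines $N$ up to second order along the horizontal lines. On certain three-dimensional Heisenberg subgroups, the differential of the remainder solves a parabolic system with zero initial data. So $N$ agrees with Kaplan's norm on each of these subgroups. Several of them pass through each point of the center, and the values that they assign to $N$ there are compatible only if $G$ is of Heisenberg type.

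\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the notation, the basic property of gradient lines, and some formulas in step two. Section~\ref{s:proofs} contains the proofs of Theorem~\ref{t:main} and of its corollaries. In Section~\ref{s:examples} we check the converse statement, show the two obstructions in concrete groups, and discuss the hypotheses.

\section{Preliminaries}\label{s:prelim}

\subsection{Carnot groups and gauges}
A general reference is \cite{BLU}.

\begin{definition}
A (subRiemannian) \emph{Carnot group} is a connected, simply connected Lie group $G$ whose Lie algebra is decomposed as $\g=V_1\oplus\dots\oplus V_s$, with $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=\{0\}$, together with a scalar product on $V_1$. Its \emph{rank} is $m:=\dim V_1$ and its \emph{homogeneous dimension} is $Q:=\sum_jj\dim V_j$.
\end{definition}

We always assume $m\geq2$, and we set $G^*:=G\setminus\{1_G\}$. The horizontal gradient $\nabla f:=\sum_i(X_if)X_i$ is viewed both as a vector field and as a $V_1$-valued function. The sub-Laplacian is $L:=\sum_iX_i^2$. Left- and right-invariant fields are related by $Y(g)=(\Ad_gY)^\dagger(g)$.

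We denote by $x(g)$ the $V_1$-component of $\log g$. The map $x:G\to V_1$ is a homomorphism, and both $\df x(Y)$ and $\df x(Y^\dagger)$ are equal to the $V_1$-component of $Y$.

The dilation $\delta_\tau$ is the automorphism that acts on $V_j$ as multiplication by $\tau^j$, and $\vec\delta(g):=\frac{\df}{\df\tau}\delta_\tau(g)|_{\tau=1}$. A function $f$ is \emph{homogeneous of degree $a$} if $f\circ\delta_\tau=\tau^af$ for all $\tau>0$. If such an $f$ is $C^1$, then $\vec\delta f=af$, and for $Y\in V_j$ the functions $Yf$ and $Y^\dagger f$ are homogeneous of degree $a-j$.

The sublevel sets of a gauge $N$ are compact and form a basis of neighborhoods of $1_G$. A continuous function on $G^*$ that is homogeneous of degree $a$ is bounded by a multiple of $N^a$.

If $Q\geq3$, then $-L$ has a unique fundamental solution $\Gamma$ that is homogeneous of degree $2-Q$. It is smooth and positive on $G^*$, see \cite{Folland} and \cite[Chapter 5]{BLU}. Thus $\Gamma^{1/(2-Q)}$ is a smooth gauge.

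\subsection{Gradient lines}
Equation \eqref{e:infty} says that the slope is constant along gradient lines. This observation goes back to Aronsson \cite{Aronsson}. For polarizable groups, these lines are the radial curves of \cite{BT}.

\begin{lemma}\label{l:lines}
Let $N$ be an $\infty$-harmonic gauge of class $C^2$, and let $g\in G^*$ be such that $c:=|\nabla N(g)|>0$. Then $g$ lies on an integral curve $\gamma:(0,\infty)\to G^*$ of $\nabla N/c$ with
\[
|\nabla N(\gamma(t))|=c,\qquad N(\gamma(t))=ct,\qquad\lim_{t\to0}\gamma(t)=1_G .
\]
Moreover,
\begin{equation}\label{e:bound}
|\nabla N|^2|x|^2\leq N^2\qquad\text{on }G^*.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma$ be the maximal integral curve of $\nabla N/c$ in $G^*$ through $g$. By \eqref{e:infty} the slope equals $c$ along $\gamma$, so $(N\circ\gamma)'=c$. After a shift of time we have $N(\gamma(t))=ct$. The sets $\{a\leq N\leq b\}$ with $0<a\leq b$ are compact in $G^*$, hence $\gamma$ is defined on $(0,\infty)$. It tends to $1_G$ as $t\to0$.

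The curve $x\circ\gamma$ has unit speed, so $|x(\gamma(t))|\leq t=N(\gamma(t))/c$. This proves \eqref{e:bound} at $g$. At points where $\nabla N=0$ the inequality is trivial.
\end{proof}

We shall use the following part of the stable manifold theorem, see \cite[Chapter IX, Theorem 6.1]{Hartman}. It does not require hyperbolicity.

\begin{theorem}\label{t:stable}
Let $W$ be a $C^1$ vector field that vanishes at a point $p$. If its Jacobian at $p$ has an eigenvalue with negative real part, then some non-constant integral curve of $W$ converges to $p$ as $t\to+\infty$.
\end{theorem}

The transpose of this Jacobian is the map $\df f_p\mapsto\df(Wf)_p$, for $f$ smooth. We call this map the \emph{linearization} of $W$ at $p$.

\subsection{Groups of step two}\label{ss:two}
Let $G$ have step two. We fix a basis of $V_2$ and use it to identify $V_2$ and $V_2^*$ with $\R^k$. In exponential coordinates the product is $(x,z)(x',z')=(x+x',z+z'+\frac12[x,x'])$. For $\mu\in V_2^*$, the skew-symmetric map $J_\mu=\sum_a\mu_aJ_a$ of $V_1$ is defined by $\langle J_\mu x,y\rangle=\mu([x,y])$. Then
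\[
\nabla f=\nabla_xf+\tfrac12J_{f_z}x .
\]

\begin{definition}
The group $G$ is a \emph{M\'etivier group} \cite{Metivier} if $[X,V_1]=V_2$ for all $X\in V_1\setminus\{0\}$. Equivalently, $J_\mu$ is invertible for all $\mu\neq0$. It is of \emph{Heisenberg type} if $V_2^*$ has a scalar product for which $J_\mu^2=-|\mu|^2\,\mathrm{id}$ for all $\mu$. In this case \emph{Kaplan's norm} is $(|x|^4+16|z|^2)^{1/4}$, where $|z|$ is the dual norm.
\end{definition}

Let $S$ be the unit sphere of $V_1$. On $\{x\neq0\}$ we use the coordinates
\[
r=|x|,\qquad\theta=x/r\in S,\qquad\zeta=z/r^2\in\R^k .
\]
Functions of $(\theta,\zeta)$ are the functions that are homogeneous of degree $0$. We write $\nabla_\theta$ for the gradient on $S$, and $E:=\sum_a\zeta_a\partial_{\zeta_a}$. For functions $f,f'$ of $(\theta,\zeta)$ we set
\begin{equation}\label{e:Lambda}
\Lambda f:=r\nabla f=-2(Ef)\theta+\nabla_\theta f+\tfrac12J_{f_\zeta}\theta,\qquad b(f,f'):=\langle\Lambda f,\Lambda f'\rangle .
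\end{equation}
The last two summands of $\Lambda f$ are orthogonal to $\theta$. To a function $F(\theta,\zeta)$ we associate the vector field $\cD_F$ and the function $\psi_F$ on $S\times\R^k$ given by
\begin{equation}\label{e:DF}
\cD_Ff:=\langle\theta+\Lambda F,\Lambda f\rangle=-2Ef+b(F,f),\qquad\psi_F:=|\theta+\Lambda F|^2 .
\end{equation}
If $N=re^F$, then $\nabla N=e^F(\theta+\Lambda F)$, and so
\begin{equation}\label{e:reduced}
|\nabla N|^2=e^{2F}\psi_F,\qquad N\langle\nabla N,\nabla f\rangle=e^{2F}\cD_Ff .
\end{equation}
In particular, $N$ is $\infty$-harmonic on $\{x\neq0\}$ if and only if $\cD_F(e^{2F}\psi_F)=0$.

Assume now that $G$ is a M\'etivier group. Then the matrix $M(\theta)$ with entries $\langle J_a\theta,J_b\theta\rangle$ is positive definite. We set
\[
K:=M^{-1},\qquad\kappa(\theta,\zeta):=K(\theta)\zeta,\qquad P(\theta,\zeta):=\langle K(\theta)\zeta,\zeta\rangle .
\]
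By construction,
\begin{equation}\label{e:kappa}
\langle J_\kappa\theta,J_\mu\theta\rangle=\mu(\zeta)\quad\forall\mu\in V_2^*,\qquad|J_\kappa\theta|^2=P .
\end{equation}
For $v$ tangent to $S$ we have $\partial_vK=-K(\partial_vM)K$, hence $\partial_vP=-2\langle J_\kappa v,J_\kappa\theta\rangle$. Therefore
\begin{equation}\label{e:gradP}
\nabla_\theta P=2(J_\kappa^2\theta+P\theta),\qquad\langle\nabla_\theta P,J_\kappa\theta\rangle=0 .
\end{equation}

We shall compare $N$ with the function $(r^4+16r^4P)^{1/4}=re^{F_0}$. Set
\[
\rho:=1+16P,\quad F_0:=\tfrac14\log\rho,\quad\cD:=\cD_{F_0},\quad\psi:=\psi_{F_0},
\]
\[
R:=\log\bigl(1+16|\nabla_\theta P|^2/\rho\bigr),\quad h:=R-2F_0 .
\]

\begin{lemma}\label{l:model}
We have $\psi=e^R/\rho$ and $e^{2F_0}\psi=e^h$. Moreover, for every $f$,
\begin{align}
\cD f&=\rho^{-1}\bigl(4\langle J_\kappa\theta+\nabla_\theta P,\nabla_\theta f\rangle+2\langle\nabla_\theta P,J_{f_\zeta}\theta\rangle\bigr),\label{e:D}\\
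\cD h&=\cD R-32\rho^{-2}|\nabla_\theta P|^2,\label{e:Dh}\\
b(f,h)+2\cD f&=b(f,R)-4Ef .\label{e:bh}
\end{align}
\end{lemma}

\begin{proof}
Since $EP=2P$ and $P_\zeta=2\kappa$, we have $\Lambda P=-4P\theta+\nabla_\theta P+J_\kappa\theta$. Hence
\[
\theta+\Lambda F_0=\rho^{-1}\bigl(\theta+4\nabla_\theta P+4J_\kappa\theta\bigr).
\]
The three summands are mutually orthogonal by \eqref{e:gradP}. This gives $\psi=\rho^{-2}(\rho+16|\nabla_\theta P|^2)=e^R/\rho$, and so $e^{2F_0}\psi=e^h$.

Pairing the same vector with $\Lambda f$ gives \eqref{e:D}, because $2\langle J_\kappa\theta,J_{f_\zeta}\theta\rangle=2Ef$ by \eqref{e:kappa}. From \eqref{e:D} and \eqref{e:gradP} we get $\cD P=4|\nabla_\theta P|^2/\rho$, which implies \eqref{e:Dh}. Finally, \eqref{e:bh} follows from $b(F_0,f)=\cD f+2Ef$.
\end{proof}

\section{Proof of main results}\label{s:proofs}

Throughout this section, $N$ is a normalized $\infty$-harmonic gauge of class $C^2$. We write
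\[
\varphi:=|\nabla N|^2,\qquad\cH:=\exp(V_1)\setminus\{1_G\} .
\]

\subsection{The gauge along the horizontal lines}

\begin{proposition}\label{p:lines}
We have $\{\varphi=1\}=\cH$. At every point of $\cH$ we have $N=|x|$ and $\df N=\df|x|$.
\end{proposition}

\begin{proof}
Let $X\in V_1$ be a unit vector, and set $c:=N(\exp X)$ and $\gamma(t):=\exp(tX)$ for $t>0$. Then $N(\gamma(t))=ct$, so $\langle\nabla N,X\rangle=c$ along $\gamma$. On the other hand, \eqref{e:bound} gives $|\nabla N|\leq c$ along $\gamma$. Hence
\begin{equation}\label{e:cX}
\nabla N(\gamma(t))=cX .
\end{equation}
The non-negative $C^1$ function $N^2-\varphi|x|^2$ thus vanishes along $\gamma$, and so does its differential.

Fix $Y\in V_j$ with $j\geq2$, and set $y(t):=(Y^\dagger N)(\gamma(t))$. Since $Y^\dagger|x|^2=0$, the vanishing of the differential gives $(Y^\dagger\varphi)(\gamma(t))=2cy(t)/t$. By \eqref{e:cX} and \eqref{e:transport},
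\[
y'(t)=\frac1{2c}(Y^\dagger\varphi)(\gamma(t))=\frac{y(t)}t .
\]
By homogeneity we also have $y(t)=t^{1-j}y(1)$. These two relations force $y=0$.

The vectors $Y^\dagger$ with $Y\in V_2\oplus\dots\oplus V_s$ span the kernel of $\df x$. Together with \eqref{e:cX}, this shows that $\df N=c\,\df|x|$ at the points of $\gamma$. Consequently, the differential of $N/|x|$ vanishes at every point of $\cH$. Since $m\geq2$, the manifold $\cH$ is connected, so $c$ does not depend on $X$.

The set $\{\varphi=1\}$ is not empty. By Lemma~\ref{l:steepest} it is contained in $\cH$, and $N=|x|$ on it. Thus $c=1$, and \eqref{e:cX} gives $\varphi=1$ on all of $\cH$.
\end{proof}

\subsection{Comparison with the dilations}
Consider on $G^*$ the $C^1$ vector field $W:=N\nabla N-\vec\delta$. At the point $\exp(tX)$, with $|X|=1$ and $t>0$, both $N\nabla N$ and $\vec\delta$ are equal to $tX$. Hence $W$ vanishes on $\cH$.

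\begin{lemma}\label{l:spectrum}
At every $p\in\cH$, all eigenvalues of the linearization of $W$ have zero real part.
\end{lemma}

\begin{proof}
We have $W\varphi=0$, by \eqref{e:infty} and because $\varphi$ is homogeneous of degree $0$. Suppose that some eigenvalue has non-zero real part. By Theorem~\ref{t:stable}, a non-constant integral curve of $W$ or of $-W$ converges to $p$. Along this curve $\varphi$ is constant, hence equal to $\varphi(p)=1$. By Proposition~\ref{p:lines} the curve is contained in $\cH$, where $W=0$. So it is constant, which is a contradiction.
\end{proof}

\begin{proposition}\label{p:metivier}
If $G$ has an $\infty$-harmonic gauge of class $C^2$, then $G$ is abelian or a M\'etivier group.
\end{proposition}

\begin{proof}
We claim that
\begin{equation}\label{e:onto}
[X,V_{j-1}]=V_j,\qquad\forall X\in V_1\setminus\{0\},\ \forall j\geq2 .
\end{equation}
Suppose that this fails for a unit vector $X$ and an index $j$. Choose a non-zero $\xi\in\g^*$ that vanishes on $[X,V_{j-1}]$ and on all $V_i$ with $i\neq j$. Then $\xi\circ\ad_X=0$ and $\xi(V_1)=\{0\}$.

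Let $f:=\xi\circ\log$ and $p:=\exp X$. The function $f$ is homogeneous of degree $j$, so
\[
Wf=N\sum_i(X_iN)(X_if)-jf .
\]
In exponential coordinates, left-invariant fields act by
\[
(Yf)(\exp v)=\sum_{n\geq0}c_n\,\xi(\ad_v^nY),\qquad\text{where }\sum_{n\geq0}c_n\tau^n=\frac{\tau}{1-e^{-\tau}} .
\]
In particular $(X_if)(p)=0$ for all $i$. Since $N(p)=1$ and $\nabla N(p)=X$, it follows that
\[
\df(Wf)_p=\df(Xf)_p-j\,\df f_p .
\]
For $n\geq1$, the derivative of $v\mapsto\ad_v^nX$ at $v=X$ in the direction $v'$ is $-\ad_X^nv'$, which is annihilated by $\xi$. Thus $\df(Xf)_p=0$. Hence $-j$ is an eigenvalue of the linearization of $W$ at $p$, against Lemma~\ref{l:spectrum}. This proves \eqref{e:onto}.

It remains to show that $V_3=\{0\}$. This amounts to the known fact that a group of step at least three contains an abnormal horizontal line, see \cite{LN}; here is a proof. Suppose that $\xi\in V_3^*$ is non-zero. By \eqref{e:onto} with $j=3$, the linear map $V_1\to V_2^*$, $X\mapsto\xi\circ\ad_X$, is injective. So $\dim V_2\geq m$. But \eqref{e:onto} with $j=2$ gives $\dim V_2\leq m-1$, because $[X,X]=0$.
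\end{proof}

\subsection{The expansion to second order}
In this subsection and the next, $G$ is a M\'etivier group and $N$ is smooth. We use the notation of Section~\ref{ss:two} and write $N=re^F$, with $F$ smooth on $S\times\R^k$.

For a smooth function $f$, the notation $f=O(|\zeta|^n)$ means that $f$ vanishes to order $n$ on $\{\zeta=0\}$. Its derivatives of order $i\leq n$ are then $O(|\zeta|^{n-i})$.

\begin{lemma}\label{l:second}
The function $w:=F-F_0$ is $O(|\zeta|^3)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:lines} we have $F=\frac12\langle A(\theta)\zeta,\zeta\rangle+O(|\zeta|^3)$, for some symmetric matrix $A(\theta)$. Then \eqref{e:Lambda} gives
\[
\Lambda F=\tfrac12J_{A\zeta}\theta+O(|\zeta|^2),\qquad\Lambda\zeta_a=-2\zeta_a\theta+\tfrac12J_a\theta .
\]
Since $\vec\delta\zeta_a=0$, we obtain from \eqref{e:reduced} and \eqref{e:DF} that
\[
W\zeta_a=e^{2F}\cD_F\zeta_a=\bigl((\tfrac14MA-2I)\zeta\bigr)_a+O(|\zeta|^2).
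\]
Thus, at the point $(x,z)=(\theta,0)$, the linearization of $W$ preserves the span of $\df\zeta_1,\dots,\df\zeta_k$, and its eigenvalues on this span are those of $\frac14MA-2I$.

The matrix $MA$ is conjugate to the symmetric matrix $M^{1/2}AM^{1/2}$, so it is diagonalizable with real eigenvalues. By Lemma~\ref{l:spectrum} we conclude that $\frac14MA=2I$, that is, $A=8K$. Hence $F=4P+O(|\zeta|^3)$, and the same holds for $F_0$.
\end{proof}

We next write the equation satisfied by $w$. Set
\[
\beta:=b(w,w),\qquad\eta:=\psi^{-1}(2\cD w+\beta).
\]
By \eqref{e:DF} and Lemma~\ref{l:model}, we have $\cD_F=\cD+b(w,\cdot)$ and $e^{2F}\psi_F=e^{h+2w}(1+\eta)$. The equation $\cD_F(e^{2F}\psi_F)=0$ therefore reads
\[
(1+\eta)\bigl(\cD h+b(w,h)+2\cD w+2\beta\bigr)+\cD\eta+b(w,\eta)=0 .
\]
Using \eqref{e:bh}, we rewrite it as
\begin{equation}\label{e:w}
\begin{split}
4Ew-2\cD(\psi^{-1}\cD w)={}&(1+\eta)\bigl(\cD h+b(w,R)+2\beta\bigr)-4\eta Ew\\
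&+\cD(\psi^{-1}\beta)+b(w,\eta).
\end{split}
\end{equation}
By \eqref{e:D}, the components of $\cD$ along $S$ are $O(|\zeta|)$, and those along $\R^k$ are $O(|\zeta|^2)$. Together with Lemma~\ref{l:second}, this gives
\begin{equation}\label{e:orders}
w=O(|\zeta|^3),\qquad R,\ \beta,\ \eta=O(|\zeta|^4).
\end{equation}

\subsection{The gauge on Heisenberg subgroups}

\begin{proposition}\label{p:subgroups}
Let $z\in V_2\setminus\{0\}$, and let $\theta_0\in S$ be a critical point of $P(\cdot,z)$. Then
\[
N(r\theta_0,z)^4=r^4+16P(\theta_0,z),\qquad\forall r\geq0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: an invariant cylinder.}
Let $\zeta_0$ be the positive multiple of $z$ with $P(\theta_0,\zeta_0)=1$, and set $\mu:=K(\theta_0)\zeta_0$. By \eqref{e:gradP} we have $J_\mu^2\theta_0=-\theta_0$. Hence
\[
\theta(\alpha):=\cos\alpha\,\theta_0+\sin\alpha\,J_\mu\theta_0
\]
is a great circle, and $\theta'(\alpha)=J_\mu\theta(\alpha)$. Let $\Pi\subseteq V_1$ be its plane.

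For every $\theta\in S$ we have $M(\theta)\mu=[\theta,J_\mu\theta]$, and this bracket is constant along the circle. Thus $K(\theta(\alpha))\zeta_0=\mu$ for all $\alpha$. On the cylinder
\[
\Sigma:=\{(\theta(\alpha),t\zeta_0):\alpha\in\R/2\pi\mathbb Z,\ t\geq0\}
\]
we therefore have $\kappa=t\mu$, $P=t^2$ and, by \eqref{e:gradP}, $\nabla_\theta P=0$. It follows that $R$ and $\df R$ vanish on $\Sigma$, and that $\psi^{-1}=\rho=1+16t^2$ there. The fields $E$ and $\cD$ are tangent to $\Sigma$. Their restrictions are $t\partial_t$ and, by \eqref{e:D},
\[
D:=\frac{4t}{\rho}\,\partial_\alpha .
\]

\emph{Step 2: notation.}
Near the circle, we parametrize $S$ by $\sqrt{1-|\sigma|^2}\,\theta(\alpha)+\sigma$, with $\sigma\in\Pi^\perp$. We regard a differential as the vector of the partial derivatives in the coordinates $(\alpha,\sigma,\zeta)$. Let
\[
u=(u',u''):=\df w|_\Sigma,
\]
where $u'$ collects the derivatives in $(\alpha,\sigma)$ and $u''$ those in $\zeta$. Our aim is to prove that $u=0$.

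Fix $T>0$ and restrict to $0\leq t\leq T$; constants may depend on $T$. We denote by $O^*$ any quantity on $\Sigma$ that is bounded by $Ct(|u|+|Du|)$.

Since $\cD$ is tangent to $\Sigma$, for every smooth $f$ we have
\begin{equation}\label{e:B}
\df(\cD f)=(D+B)\,\df f\qquad\text{on }\Sigma,
\end{equation}
where $B$ is the transposed Jacobian of the components of $\cD$. Recall that the components along $S$ are $O(|\zeta|)$ and those along $\R^k$ are $O(|\zeta|^2)$. Hence $B=B_0(\alpha)+O(t)$, where $B_0$ has the form $B_0(v',v'')=(0,n(\alpha)v')$ for a matrix $n(\alpha)$. In particular, $B^2=O(t)$. Also $DB=O(t)$, because $D$ has a factor $t$.

Finally, if $\Phi$ is a smooth matrix-valued function on $\Sigma$ that vanishes for $t=0$, then
\begin{equation}\label{e:Phi}
\Phi u=O^*,\qquad(D+B)(\Phi u)=O^* .
\end{equation}

\emph{Step 3: the differential of the left-hand side of \eqref{e:w}.}
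On $\Sigma$ we have $\df(Ew)=t\partial_tu+(0,u'')$. Moreover, \eqref{e:B} gives
\[
\df\bigl(\cD(\psi^{-1}\cD w)\bigr)=(D+B)\bigl(\rho(D+B)u+(\cD w)\,\df(\psi^{-1})\bigr).
\]
Since $\cD w=4t\rho^{-1}\partial_\alpha w$ on $\Sigma$, the term $(\cD w)\,\df(\psi^{-1})$ has the form $\Phi u$ of \eqref{e:Phi}. As $D\rho=0$, the whole expression equals
\[
\rho\bigl(D^2u+2BDu+(DB)u+B^2u\bigr)+O^*=\rho D^2u+2\rho\,(0,nDu')+O^* .
\]

\emph{Step 4: the differential of the right-hand side of \eqref{e:w} is $O^*$.}
We go through the terms, using \eqref{e:orders} in each of them.
\begin{itemize}
\item The function $\cD h$ and its differential vanish on $\Sigma$. This follows from \eqref{e:Dh} and \eqref{e:B}, because $\df R$ and $\nabla_\theta P$ vanish on $\Sigma$.
\item The function $b(w,R)$ vanishes on $\Sigma$. Its differential there is bounded by $C|u|$ times the Hessian of $R$, so it is $O^*$.
\item The function $\beta$ is a quadratic form in $\df w$, and the first and second derivatives of $w$ vanish for $\zeta=0$. Thus $\beta$, $\df\beta$ and $\df(\psi^{-1}\beta)$ all have the form $\Phi u$ on $\Sigma$. By \eqref{e:B} and \eqref{e:Phi}, the quantities $\beta$, $\df\beta$ and $\df(\cD(\psi^{-1}\beta))$ are $O^*$.
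\item Both $\eta$ and $Ew$ are $O^*$ on $\Sigma$, and their differentials are bounded. So $\df(\eta Ew)=O^*$.
\item By \eqref{e:B} we have $|\df\eta|\leq C(|u|+|Du|)$ on $\Sigma$. Each partial derivative of $b(w,\eta)$ is a sum of terms $\partial^2w\,\partial\eta$, $\partial w\,\partial^2\eta$ and $\partial w\,\partial\eta$, with smooth coefficients. Terms of the first kind are $O^*$ because $\partial^2w=O(t)$. The others are $O^*$ because $\partial\eta$ and $\partial^2\eta$ are $O(t)$.
\end{itemize}
The factor $1+\eta$ and its differential are bounded, so the first three items also cover the product in \eqref{e:w}.

\emph{Step 5: an energy estimate.}
By Steps 3 and 4, the function $u$ solves the parabolic system
\begin{equation}\label{e:system}
4t\partial_tu+4(0,u'')-2\rho D^2u=(0,4\rho\,nDu')+O^* .
\end{equation}
Choose $\epsilon\in(0,1]$ such that $\epsilon\rho\|n\|\leq1$ for all $\alpha$ and all $t\leq T$, where $\|n\|$ is the operator norm. For $v=(v',v'')$ set
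\[
\|v\|_\epsilon^2:=\int_0^{2\pi}\bigl(|v'|^2+\epsilon^2|v''|^2\bigr)\,\df\alpha .
\]
We take the scalar product of \eqref{e:system} with $(u',\epsilon^2u'')$ and integrate in $\alpha$. Since $D$ is skew-symmetric on each circle, we get
\[
\begin{split}
2t\frac{\df}{\df t}\|u\|_\epsilon^2&+4\epsilon^2\int|u''|^2\,\df\alpha+2\rho\|Du\|_\epsilon^2\\
&\leq4\epsilon\int|u''||Du'|\,\df\alpha+Ct\|u\|_\epsilon\bigl(\|u\|_\epsilon+\|Du\|_\epsilon\bigr).
\end{split}
\]
We have $4\epsilon|u''||Du'|\leq4\epsilon^2|u''|^2+|Du'|^2$ and $Ct\|u\|_\epsilon\|Du\|_\epsilon\leq\|Du\|_\epsilon^2+C^2t^2\|u\|_\epsilon^2$. As $\rho\geq1$, we obtain
\[
\frac{\df}{\df t}\|u\|_\epsilon^2\leq C'\|u\|_\epsilon^2\qquad\text{for }0<t\leq T .
\]
Since $u$ vanishes for $t=0$, Gronwall's lemma gives $u=0$ for $t\leq T$.

As $T$ is arbitrary, $\df w=0$ on $\Sigma$. Since $w=0$ for $t=0$, we have $w=0$ on $\Sigma$. For $r>0$ the point $(\theta_0,z/r^2)$ belongs to $\Sigma$, so
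\[
N(r\theta_0,z)^4=r^4\bigl(1+16P(\theta_0,z/r^2)\bigr)=r^4+16P(\theta_0,z).
\]
The case $r=0$ follows by continuity.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
After multiplying $N$ by a constant, we may assume that it is normalized. If $G$ is abelian, then $N=|x|$ by Proposition~\ref{p:lines}. Otherwise $G$ is a M\'etivier group, by Proposition~\ref{p:metivier}.

Fix $z\neq0$. We apply Proposition~\ref{p:subgroups}, with $r=0$, at a maximum point and at a minimum point of $P(\cdot,z)$. This gives
\[
16\max_SP(\cdot,z)=N(0,z)^4=16\min_SP(\cdot,z).
\]
Hence $P$ does not depend on $\theta$, and the matrices $K$ and $M$ are constant. Set $|\mu|^2:=\langle M\mu,\mu\rangle$. Then $|J_\mu\theta|=|\mu|$ for all $\theta\in S$. Since $J_\mu$ is skew-symmetric, this means that $J_\mu^2=-|\mu|^2\,\mathrm{id}$. Thus $G$ is of Heisenberg type, and the dual norm on $V_2$ is given by $|z|^2=\langle Kz,z\rangle$.

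Every $\theta\in S$ is now a critical point of $P(\cdot,z)$. So Proposition~\ref{p:subgroups} and Proposition~\ref{p:lines} give $N^4=|x|^4+16|z|^2$ on all of $G$.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c:polar}]
If $G$ is polarizable, then $\Gamma^{1/(2-Q)}$ is a smooth $\infty$-harmonic gauge, and Theorem~\ref{t:main} applies. The converse is due to Balogh and Tyson \cite{BT}; we recall it in Section~\ref{ss:Htype}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:two}]
The field $|\nabla u_p|^{p-2}\nabla u_p$ is a non-zero constant multiple of $N^{1-Q}|\nabla N|^{p-2}\nabla N$. Hence, on the open set where $\nabla N\neq0$, the function $u_p$ is $p$-harmonic if and only if
\[
LN-(Q-1)\frac{|\nabla N|^2}{N}+(p-2)\frac{\Delta_\infty N}{|\nabla N|^2}=0 .
\]
Subtracting these equations for two values of $p$, we get $\Delta_\infty N=0$ on that set. Where $\nabla N=0$ this holds trivially. We conclude by Theorem~\ref{t:main}.
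\end{proof}

\section{Some examples}\label{s:examples}

\subsection{Groups of Heisenberg type}\label{ss:Htype}
In a group of Heisenberg type we have $P=|\zeta|^2$, and $re^{F_0}$ is Kaplan's norm. Since $\nabla_\theta P=0$, we have $R=0$, and \eqref{e:Dh} gives $\cD h=0$. By \eqref{e:reduced}, Kaplan's norm is $\infty$-harmonic on $\{x\neq0\}$, hence on $G^*$ by continuity. By \cite{Kaplan} it is a multiple of $\Gamma^{1/(2-Q)}$, so the group is polarizable. In the abelian case, $\Gamma^{1/(2-Q)}$ is a multiple of $|x|$, which has constant slope.

\subsection{The two obstructions}
Consider the Engel group, with orthonormal basis $X,Y$ of $V_1$ and non-trivial brackets $[X,Y]=Y_2$ and $[X,Y_2]=Y_3$. Here $[Y,V_2]=\{0\}\neq V_3$. If there were an $\infty$-harmonic gauge of class $C^2$, then the linearization of $W$ at $\exp Y$ would have the eigenvalue $-3$, which Lemma~\ref{l:spectrum} forbids.

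Consider next the five-dimensional Heisenberg group, with orthonormal basis $X_1,Y_1,X_2,Y_2$ of $V_1$ and non-trivial brackets $[X_i,Y_i]=a_iZ$, where $a_1,a_2>0$. It is a M\'etivier group, so the first obstruction does not occur. The critical values of $P(\cdot,Z)$ are $a_1^{-2}$ and $a_2^{-2}$. By Proposition~\ref{p:subgroups}, a normalized smooth $\infty$-harmonic gauge must satisfy
\[
N(\exp Z)^4=16a_1^{-2}=16a_2^{-2}.
\]
Such a gauge therefore exists only if $a_1=a_2$. In particular, its existence depends on the scalar product on $V_1$, and not only on the group.

\subsection{On the hypotheses}
Theorem~\ref{t:main} is a global statement, and the positivity of $N$ cannot be dropped. Indeed, on every Carnot group the function $|x|$ is $1$-homogeneous, and it is smooth, positive and $\infty$-harmonic on the dilation-invariant neighborhood $\{x\neq0\}$ of $\cH$. Likewise, each linear coordinate of $x$ is smooth, $1$-homogeneous and $\infty$-harmonic on all of $G$.

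As for regularity, Proposition~\ref{p:metivier} only needs $N$ to be of class $C^2$, whereas Proposition~\ref{p:subgroups} uses higher derivatives. We do not know whether Theorem~\ref{t:main} holds for gauges of class $C^2$. This does not affect Corollary~\ref{c:polar}, since $\Gamma$ is smooth.

\end{document}
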